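\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{leftmargin=*,itemsep=3pt,label=(\roman*)}
\allowdisplaybreaks[2]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\re}{Re}

\title[Minimal blow-up on $\mathbb T^3$]
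{Minimal blow-up solutions for the energy-critical focusing NLS on $\mathbb T^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For the focusing quintic nonlinear Schr\"odinger equation on the
three-dimensional torus with small mass, we determine the least energy
of a blow-up solution whose kinetic energy stays below or near that of
the Euclidean ground state. It is the ground-state energy plus the
energy of the constant with the same mass. This minimum is attained,
and every minimal solution is a single bubble on a constant background.
More generally, a bubble can collapse on any smooth even background
that does not vanish at the origin. For even solutions, the value of
the background at that point determines the scale and the phase of the
bubble through an explicit universal law. The proof combines energy
coercivity with qualitative local decay for the linearized flow, and
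identifies the parabolic blow-up limit with a linear Neumann problem.
\end{abstract}
\maketitle

\section{Introduction}

Let $\T^3=(\R/2\pi\Z)^3$. We study the formation of singularities for
\begin{equation}\label{eq:nls}
 \ii\partial_tu+\Delta u=-|u|^4u,\qquad u(0)\in H^1(\T^3).
\end{equation}
The flow conserves
\[
 M(u)=\|u\|_2^2,\qquad E(u)=\tfrac12\|\nabla u\|_2^2-\tfrac16\|u\|_6^6.
\]
The Euclidean ground state and its kinetic energy are
\[
 W(x)=\Big(1+\frac{|x|^2}{3}\Big)^{-\frac12},\qquad
 G=\|\nabla W\|_{L^2(\R^3)}^2=3E(W).
\]
We describe its phase and scale by one parameter $q\in\C\setminus\{0\}$:
\begin{equation}\label{eq:bubble}
 W_q(x)=q\Big(|x|^2+\frac{|q|^4}{3}\Big)^{-\frac12}
 =\e^{\ii\theta}\lambda^{-\frac12}W\Big(\frac x\lambda\Big),
 \qquad \lambda=\frac{|q|^2}{3},\quad\theta=\arg q.
\end{equation}
Fix a radial cutoff $\chi$, supported in $|x|<1$ and equal to one for
$|x|\le\frac12$. We regard $B_q=\chi W_q$ as a function on $\T^3$.

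Chen and Wang~\cite{CW} proved that the solution is global if initially
\[
 \|\nabla u\|_2^2+c_0M(u)<G,\qquad E(u)+\frac{c_0}{2}M(u)<\frac G3,
\]
where $c_0>0$ is the best second Sobolev constant of $\T^3$. This leaves
open at what energy a ground state can collapse, and how it does so.
A collapsing bubble carries energy $\frac G3$ but no mass, so the mass
has to stay in the background. This suggests adding to $\frac G3$ the
energy of a constant of mass $m$:
\[
 e(m)=\frac G3-\frac{m^3}{6(2\pi)^6}.
\]
Our main result shows that $e(m)$ is the exact threshold. A solution is
called even if $u(t,-x)=u(t,x)$. Throughout,
\[
 \kappa=\frac{2}{\sqrt\pi}\,\e^{-\ii\pi/4}.
\]

\begin{theorem}\label{thm:main}
There are $m_0,\eta>0$ with the following property. Let $0<m\le m_0$,
and consider the solutions of \eqref{eq:nls} of mass $m$ that blow up at
a finite time $T$ and satisfy
\begin{equation}\label{eq:small}
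 \limsup_{t\uparrow T}\|\nabla u(t)\|_2^2\le G+\eta.
\end{equation}
\begin{enumerate}
\item Every such solution has $E(u)\ge e(m)$.
\item There is such a solution with $E(u)=e(m)$, and it can be chosen even.
\item If $E(u)=e(m)$, then there are a constant $a\in\C$ with
$(2\pi)^3|a|^2=m$ and parameters $q(t)$, $x(t)$ such that
\[
 u(t)-B_{q(t)}(\cdot-x(t))\to a\quad\text{in }H^1,
 \qquad |q(t)|\lesssim\sqrt{T-t}.
\]
If $u$ is even, then $x(t)$ can be taken constant, and
$q(t)/\sqrt{T-t}\to\kappa a$. In particular,
\[
 \lambda(t)=\Big(\frac{m}{6\pi^4}+o(1)\Big)(T-t).
\]
\end{enumerate}
\end{theorem}

Part (i) and the decomposition in (iii) assume no symmetry. The blow-up
in (ii) has no counterpart at the Euclidean threshold, where every
solution with kinetic energy at most $G$ is global \cite{CWthreshold}.
Part (ii) and the exact law in (iii) are special cases of a result that
requires no smallness of the background.

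\begin{theorem}\label{thm:law}
Let $u^*\in C^\infty(\T^3)$ be even, and set $a=u^*(0)$.
\begin{enumerate}
\item Let $u$ be an even solution on $[0,T)$, $T<\infty$, such that
\begin{equation}\label{eq:one-bubble}
 u(t)-B_{q(t)}\to u^*\ \text{ in }H^1,\qquad q(t)\to0
 \qquad(t\uparrow T).
\end{equation}
Then $q(t)/\sqrt{T-t}\to\kappa a$. Thus
\[
 \frac{\lambda(t)}{T-t}\to\frac{4}{3\pi}|u^*(0)|^2,
 \qquad\text{and}\qquad
 \theta(t)\to\arg u^*(0)-\frac\pi4\quad\text{if }a\ne0.
\]
\item If $a\ne0$, then for some $T>0$ there is an even solution
satisfying \eqref{eq:one-bubble}.
\end{enumerate}
\end{theorem}

The solution in (ii) has mass $M(u^*)$ and energy $E(u^*)+\frac G3$.
At fixed mass this energy can be arbitrarily negative, so
Theorem~\ref{thm:main}(i) needs a restriction such as \eqref{eq:small}.
We do not prove uniqueness of minimal solutions, and the exact law
remains open without evenness.

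On $\R^3$, Ortoleva and Perelman~\cite{OP} constructed solutions
concentrating $W$ in infinite time. Schmid~\cite{Schmid} obtained
finite-time blow-up with a continuum of rates, and Kim~\cite{Kim}
recently obtained smooth solutions with $\lambda(t)\sim(T-t)^{2L}$,
$L\ge1$. These are constructions of particular radial solutions. Here
the domain is compact, and the law holds for all even solutions with a
given profile.

The principle that the profile governs the rate was developed by
Jendrej~\cite{Jendrej} for the wave equation, by Jendrej, Lawrie, and
Rodriguez~\cite{JLR} for wave maps, and by Kim, Kwon, and Oh~\cite{KKO}
for the Chern--Simons--Schr\"odinger equation. Our comparison of the
energy with that of the regular solution follows \cite{Jendrej}.
Condition \eqref{eq:small} is modeled on the one used by Duyckaerts,
Kenig, and Merle~\cite{DKM} for waves. The model for
Theorem~\ref{thm:main} is the theory of minimal-mass blow-up of
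Merle~\cite{Merle} and Rapha\"el and Szeftel~\cite{RS}.

Theorem~\ref{thm:main} uses the following Euclidean input. We write
$\cW$ for the set of all translates of the functions $W_q$.

\begin{theorem}[Su--Zhao~{\cite[Theorem 1.1]{SZ}};
Chen--Wang~{\cite[Theorem 1.1]{CWthreshold}}]\label{thm:euclidean}
Let $V$ solve the equation in \eqref{eq:nls} on $\R^3$, with
$V(0)\in\dot H^1$, $\|\nabla V(0)\|_2^2\le G$, and $E(V)\le\frac G3$.
Then $V$ is global. If $E(V)<\frac G3$, it belongs to $L^{10}_{t,x}$ and
scatters in both directions. If $E(V)=\frac G3$, then either
$V(0)\in\cW$ or $V$ scatters in at least one direction.
\end{theorem}

The proof of Theorem~\ref{thm:law} does not construct an approximate
solution. Conservation of energy shows that the remainder has size
$|q|^{1/2}$ in $H^1$. Away from its core, the bubble looks like
$q/|x|$. We rescale parabolically by $|q|$ and let $w$ be the limit of
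$r$ times the spherical mean of the bubble plus the remainder. It solves
\[
 \ii\partial_sw+\partial_r^2w=0\quad(r>0),\qquad \partial_rw(s,0)=-a,
\]
and $w(s,0)$ is the rescaled $q$. This problem can be solved explicitly.

The difficulty is the boundary condition, since the energy estimate
bounds its error terms only by $O(1)$. We gain a factor $o(1)$ from the
RAGE theorem for the linearized flow. Kim~\cite{Kim} uses a
quantitative smoothing estimate for this flow on $\R^3$. The qualitative
statement is needed only on bounded intervals of the core time scale,
so it is unaffected by waves that return around the torus.

Section~\ref{sec:linear} treats the linearized flow, and
Section~\ref{sec:modulation} contains the modulation estimates. We prove
Theorem~\ref{thm:law} in Section~\ref{sec:law} and
Theorem~\ref{thm:main} in Section~\ref{sec:proof}.

\paragraph{Notation.}
We write $f(z)=|z|^4z$, denote its real differential by $f'(z)$, and set
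$\la g,h\ra=\re\int g\bar h$. The spaces $X^1$ and $Z$ are those of
\cite{HTT,IP}, recalled in \cite[Section 3]{CW}. Solutions on $\T^3$
belong to $C_tH^1\cap X^1_{\mathrm{loc}}$. We use two facts from the
local theory \cite[Proposition 3.3]{IP}, \cite[Section 3.1]{CW}.
\begin{enumerate}[label=(L\arabic*)]
\item If $\|u(0)\|_{H^1}\le A$, $0\in I$, $|I|\le1$, and
$\|\e^{\ii t\Delta}u(0)\|_{Z(I)}$ is small in terms of $A$, then $u$
exists on $I$ and $\|u\|_{Z(I)}\lesssim\|u\|_{X^1(I)}\lesssim_A1$.
\item An $H^1$-bounded solution has infinite $Z$ norm near a finite
blow-up time.
\end{enumerate}
By (L1), a solution continues, with bounded $X^1$ norm, as long as it
stays within a small fixed distance of a compact subset of $H^1$.

\section{The linearized flow}\label{sec:linear}

In this section the spatial domain is $\R^3$. Let
$\cL h=-\Delta h-f'(W)h$, so that
\[
 \cL(h_1+\ii h_2)=L_+h_1+\ii L_-h_2,\qquad
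 L_+=-\Delta-5W^4,\quad L_-=-\Delta-W^4.
\]
The kernel of $\cL$ in $\dot H^1$ is spanned by $\ii W$,
$\Lambda W=(x\cdot\nabla+\frac12)W$, and the $\partial_jW$.
By \cite[Section 5]{DM}, there are $e_0>0$ and radial Schwartz functions
$Y_\pm$ with $-\ii\cL Y_\pm=\pm e_0Y_\pm$ and $\la\cL Y_+,Y_-\ra\ne0$.
Set $A_\pm=\cL Y_\mp$. These functions are orthogonal to the kernel, and
\[
 \la-\ii\cL h,A_\pm\ra=\pm e_0\la h,A_\pm\ra.
\]
Choose $Z_1,\dots,Z_5\in C_c^\infty$, with $Z_1,Z_2$ radial and the
others odd, whose pairing with the kernel is nondegenerate. If
$\la h,Z_j\ra=0$ for all $j$, then
\begin{equation}\label{eq:coercive}
 c\|\nabla h\|_2^2\le\la\cL h,h\ra+C\la h,A_+\ra^2+C\la h,A_-\ra^2.
\end{equation}
This follows from the radial coercivity in \cite[Section 5]{DM} and,
for the other spherical harmonics, from the nondegeneracy of $W$
\cite{BE}.

We first exclude embedded eigenvalues. See \cite{KimEmbedded} for a
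recent study of this question; the case we need has a short proof.

\begin{lemma}\label{lem:embedded}
Let $\omega\in\R\setminus\{0\}$. If $v_1,v_2\in\dot H^1$ are real and
even, $L_+v_1=\omega v_2$, and $L_-v_2=\omega v_1$, then $v_1=v_2=0$.
\end{lemma}

\begin{proof}
The equations give $v_j\in\dot H^1\cap\dot H^{-1}\subset L^2$, and hence
$v_j\in H^\infty$. Let $D=x\cdot\nabla+\frac32$. The pairings with $Dv_j$
below are justified by replacing $D$ with symmetric difference
quotients of the unitary dilation group. We may treat separately the
radial parts and the parts with spherical harmonics of degree at least two.

Pair the first equation with $Dv_1$ and the second with $Dv_2$, and add.
Since $-|x|^2x\cdot\nabla W^4\le\frac{16}{9}$, we get
\[
 \|\nabla v_1\|_2^2+\|\nabla v_2\|_2^2
 =-\frac12\int(x\cdot\nabla W^4)(5v_1^2+v_2^2)
 \le\frac{40}{9}\int\frac{v_1^2+v_2^2}{|x|^2}.
\]
In degree at least two, the Hardy constant is $\frac{25}{4}>\frac{40}9$.
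The nonradial parts therefore vanish.

Now pair the first equation with $Dv_2$ and the second with $Dv_1$. This gives
\[
 2\la\nabla v_1,\nabla v_2\ra
 =4\int W^4v_1\,x\cdot\nabla v_2+6\int W^4v_1v_2-\int(x\cdot\nabla W^4)v_1v_2.
\]
By the equations, the left side also equals
$\omega\int(v_1^2+v_2^2)+6\int W^4v_1v_2$. Thus
\[
 \omega\int(v_1^2+v_2^2)=4\int W^3v_1\,x\cdot(W\nabla v_2-v_2\nabla W).
\]
For radial functions put $J=r^2(Wv_2'-v_2W')$. Then
$J'=-\omega r^2Wv_1$, so $J=O(r^3)$ at zero and $J=O(r^{1/2})$ at
infinity. Consequently,
\[
 \omega^2\int_0^\infty(v_1^2+v_2^2)r^2\,\mathrm dr
 =-4\int_0^\infty\frac{W^2}{r}JJ'\,\mathrm dr
 =2\int_0^\infty\Big(\frac{W^2}{r}\Big)'J^2\,\mathrm dr\le0.\qedhere
\]
\end{proof}

\begin{lemma}[Local decay]\label{lem:decay}
For every $\sigma>0$ there is $K>0$ with the following property. Let $h$
be an even distributional solution on $[0,K]$ of
\[
 \partial_th=-\ii\cL h+k(t),\qquad
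 k\in L^\infty([0,K];\operatorname{span}_\R\{\ii W,\Lambda W\}),
\]
with $\|\nabla h(t)\|_2\le1$ and $\la h(t),A_\pm\ra=\la h(t),Z_j\ra=0$.
Then
\[
 \frac1K\int_0^K\!\!\int W^4|h|^2\le\sigma.
\]
\end{lemma}

\begin{proof}
Multiplication by $W^4$ is bounded on $\dot H^1$, so $-\ii\cL$ generates
a group on $\dot H^1$. It preserves $\la\cL h,h\ra$ and fixes the kernel.
Let $\mathcal H$ be the space of even functions with $\la h,A_\pm\ra=0$,
modulo $\ii W$ and $\Lambda W$. By \eqref{eq:coercive}, the form
$\la\cL h,h\ra$ makes $\mathcal H$ a Hilbert space on which the group is
isometric. The class of $h(t)$ is an orbit of this group.

The complexified group has no eigenvectors. Indeed, an eigenvector
satisfies
\[
 L_-h_2=\ii\omega h_1+c_1\Lambda W,\qquad -L_+h_1=\ii\omega h_2+c_2W.
\]
If $\omega=0$, then $c_1=c_2=0$ because $W,\Lambda W\notin\dot H^{-1}$,
and the class is zero. If $\omega\ne0$, we absorb the last terms into
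$h_1,h_2$ and apply Lemma~\ref{lem:embedded} to the real and imaginary
parts of $(h_1,-\ii h_2)$.

Map a class to $W^2$ times its representative orthogonal to the $Z_j$.
This map is compact from $\mathcal H$ to $L^2$. The conclusion is now the
operator-norm form of the RAGE theorem \cite[Theorem 5.8]{CFKS}.
\end{proof}

\section{Modulation and energy bounds}\label{sec:modulation}

Fix $u^*$ and $a$ as in Theorem~\ref{thm:law}. Let $U$ be the smooth
local solution with $U(T)=u^*$, and write $\tau=T-t$. Constants may
depend on $u^*$. For a function $\varphi$ on $\R^3$, set
$\varphi_{[q]}=\e^{\ii\theta}\lambda^{-5/2}\varphi(\cdot/\lambda)$.

If an even solution $u$ is close to $U+B_q$ for some small $q$, the
implicit function theorem gives a $C^1$ parameter $q(t)$ such that
\begin{equation}\label{eq:decomposition}
 u=U+\psi,\qquad\psi=B_q+h,\qquad\la h,(Z_j)_{[q]}\ra=0.
\end{equation}
The ratio of this parameter to the original one tends to one as the
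distance tends to zero. Put
\[
 \delta=\|h\|_{H^1},\qquad\nu^2=\int|B_q|^4|h|^2,\qquad
 \alpha_\pm=\la h,\chi(A_\pm)_{[q]}\ra.
\]
Throughout, $\delta$, $|q|$, and $\tau$ are smaller than a fixed small
constant. We repeatedly use
\begin{equation}\label{eq:sizes}
 \|B_q\|_2^2+\|B_q\|_4^4\lesssim|q|^2,\qquad
 \|B_q\|_5^5+\|B_q\|_{24/5}^4+\|\Delta B_q+f(B_q)\|_\infty\lesssim|q|.
\end{equation}

The equation $\ii\partial_t\psi+\Delta\psi+f(U+\psi)-f(U)=0$ reads
\begin{equation}\label{eq:psi}
 \ii\partial_t\psi+\Delta h+f'(B_q)h+\cR=0,\qquad
 |\cR|\lesssim1+|B_q|^4+|B_q|^3|h|^2+|h|^5.
\end{equation}
Thus $\cR$ is the sum of a bounded function and a function of size
$O(\delta^2+|q|)$ in $L^{6/5}$. Differentiating the orthogonality
conditions and the definition of $\alpha_\pm$ gives
\begin{equation}\label{eq:modulation}
 \lambda^2\frac{|\dot q|}{|q|}\lesssim\nu+\delta^2+|q|,\qquad
 |\lambda^2\dot\alpha_\pm\mp e_0\alpha_\pm|\lesssim\delta^2+|q|.
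\end{equation}
In the first bound we used the compact support of $Z_j$. In the second
we used $\nu\lesssim\delta$ and the orthogonality of $A_\pm$ to the
kernel.

On longer time scales, the tail of the bubble gives a better bound on $q$.

\begin{lemma}\label{lem:holder}
If $|q|\le\eps$ and $\delta^2\lesssim\eps$ on an interval, with $\eps$
small, then on that interval
\[
 |q(t)-q(t')|\lesssim\eps^{\frac12}\bigl(\eps+|t-t'|^{\frac14}\bigr).
\]
\end{lemma}

\begin{proof}
Take $b\in C_c^\infty(1,2)$ with integral one, and set
$b_\rho(x)=\frac{b(|x|/\rho)}{4\pi\rho|x|}$ for $C_1\eps^2\le\rho\le\eps$.
Then
\[
 \int\psi b_\rho=\Theta(q)+O(\eps^{\frac12}\rho^{\frac12}),\qquad
 \Theta(q)=\int W_qb_\rho.
\]
If $C_1$ is large, then $|D\Theta-\operatorname{Id}|\le\frac12$ on
$|q|\le\eps$. By \eqref{eq:psi},
\begin{equation}\label{eq:tail-derivative}
 \Big|\frac{\mathrm d}{\mathrm dt}\int\psi b_\rho\Big|
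 \lesssim\eps^{\frac12}\|b_\rho\|_{H^1}+\|b_\rho\|_1
 \lesssim\eps^{\frac12}\rho^{-\frac32}.
\end{equation}
Choose $\rho=C_1\eps^2+|t-t'|^{1/2}$. If this exceeds $\eps$, the
assertion follows from $|q|\le\eps$.
\end{proof}

\begin{lemma}[Relative energy]\label{lem:energy}
Set $\cE(t)=E(u)-E(U)-\frac G3-\la\ii\partial_tU,\psi\ra$. Then
\begin{gather}
 \delta^2\lesssim|q|+\alpha_+^2+\alpha_-^2+|\cE|+\|\psi\|_2^2,\label{eq:energy}\\
 |\dot\cE|+\Big|\frac{\mathrm d}{\mathrm dt}\|\psi\|_2^2\Big|
 \lesssim|q|+\delta^2.\label{eq:energy-derivative}
\end{gather}
\end{lemma}

\begin{proof}
Since $E'(U)=\ii\partial_tU$, expanding the potential energy gives
\begin{equation}\label{eq:expansion}
 \cE=E(\psi)-\frac G3-\la f(\psi),U\ra+O\bigl(\|\psi\|_2^2+\|\psi\|_4^4\bigr).
\end{equation}
Moreover,
\begin{equation}\label{eq:expansion-two}
 E(\psi)-\frac G3=\frac12\|\nabla h\|_2^2-\frac12\la f'(B_q)h,h\ra
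 +O(|q|^2+|q|\delta+\delta^3).
\end{equation}
Take a smooth even partition $\chi_1^2+\chi_2^2=1$, with $\chi_1=1$ near
zero and $\chi_1$ supported where $\chi=1$. Apply \eqref{eq:coercive} to
the rescaling of $\chi_1h$. The localization errors are
$O(\|h\|_2^2+|q|)$, and $\|h\|_2\lesssim\|\psi\|_2+|q|$. Since
$\|\psi\|_5^5\lesssim|q|+\delta^5$, this proves \eqref{eq:energy}.

The equation for $\partial_tU$ and the symmetry of $f'(U)$ give
\[
 \dot\cE=-\la\partial_tU,f(U+\psi)-f(U)-f'(U)\psi\ra.
\]
We also have
\[
 \frac{\mathrm d}{\mathrm dt}\|\psi\|_2^2
 =2\la\ii\bigl(f(U+\psi)-f(U)-f(\psi)\bigr),\psi\ra.
\]
Both right sides are $O(\|\psi\|_2^2+\|\psi\|_5^5)$, which proves
\eqref{eq:energy-derivative}.
\end{proof}

We treat blow-up solutions together with the regular solutions that
will approximate them. Suppose that \eqref{eq:decomposition} holds on
$[T_0,T)$ and that, as $t\uparrow T$,
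\begin{equation}\label{eq:terminal}
 q\to q_T,\quad\re(\bar aq_T)=0,\quad\alpha_+\to0,\quad
 \limsup\,(\delta^2+|\cE|)\le C_0|q_T|^{\frac32}.
\end{equation}
Here $C_0=C_0(u^*)$ is fixed, and $q_T=0$ is allowed. Put
\[
 \mu(t)=\sup_{[t,T)}|q|,\qquad \Gamma(t)=\alpha_-(t)^2\mu(t)^{-\frac32}.
\]
We call $u$ \emph{admissible} on $[T_0,T)$ if, in addition,
$\Gamma\le2$ there.

\begin{lemma}\label{lem:apriori}
Under \eqref{eq:terminal}, we have
\begin{equation}\label{eq:cone}
 \frac{\mathrm d}{\mathrm dt}\log\Gamma\le-\frac{e_0}{\lambda^2}
 \quad\text{almost everywhere on }\{\Gamma>\tfrac12\}.
\end{equation}
Every solution satisfying \eqref{eq:one-bubble} is admissible near $T$,
with $q_T=0$. Every admissible solution satisfies
\begin{equation}\label{eq:apriori}
 \alpha_+^2+\alpha_-^2\lesssim\mu^{\frac32},\qquad
 \delta^2\lesssim|q|+\mu^{\frac32}+\tau\mu,\qquad
 \mu\lesssim|q_T|+\sqrt\tau.
\end{equation}
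\end{lemma}

\begin{proof}
Let $\beta(t)$ and $A(t)$ be the suprema of $\delta^2$ and $|\alpha_-|$
on $[t,T)$. Integrating \eqref{eq:modulation} backward from $T$ gives
$|\alpha_+|\lesssim\beta+\mu$. By Lemma~\ref{lem:energy},
\begin{equation}\label{eq:delta}
 \delta^2\lesssim|q|+\alpha_-^2+(\beta+\mu)^2+|q_T|^{\frac32}+\tau(\beta+\mu).
\end{equation}
Taking the supremum and absorbing gives $\beta\lesssim\mu+A^2$.
Integrating the equation for $\alpha_-$ forward then gives
$A\lesssim|\alpha_-|+\mu$.

Where $\Gamma>\frac12$, it follows that
$\delta^2+|q|\lesssim|\alpha_-|^{4/3}$, and hence
$\lambda^2\frac{\mathrm d}{\mathrm dt}\log\alpha_-^2\le-\frac32e_0$.
Also $|\dot\mu|/\mu\le|\dot q|/|q|$ almost everywhere, and
$\lambda^2|\dot q|/|q|$ is small. This proves \eqref{eq:cone}.

Under \eqref{eq:one-bubble}, we have $E(u)=E(u^*)+\frac G3$ and
$\psi\to0$ in $L^2$. Thus \eqref{eq:terminal} holds with $q_T=0$. Since
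$\log|q|\to-\infty$, \eqref{eq:modulation} forces
$\int^T\lambda^{-2}\,\mathrm dt=\infty$. By \eqref{eq:cone}, $\Gamma$
eventually stays below one.

For an admissible solution $A^2\le2\mu^{3/2}$, so $\beta\lesssim\mu$.
The first two bounds in \eqref{eq:apriori} follow from this and
\eqref{eq:delta}. Lemma~\ref{lem:holder} on $[t,T)$ gives
$\mu\le|q_T|+C\mu^{1/2}(\mu+\tau^{1/4})$, which implies the third.
\end{proof}

\begin{remark}\label{rem:translation}
Suppose that $u$ is not necessarily even and that
$u(t)-B_{q(t)}(\cdot-x(t))\to u^*$ with $q\to0$. Modulate also in
$x(t)$, using all five $Z_j$. Then $\lambda|\dot x|$ obeys the first
bound in \eqref{eq:modulation}. Only Lemma~\ref{lem:holder} used the
fixed center, so we still have $\delta^2\lesssim\mu$ and
$\|\psi\|_2^2\lesssim\tau\mu$ near $T$.

Choose $t'\ge t$ with $|q(t')|=\mu(t)$. On the ball of radius
$\rho=c\mu(t)$ about $x(t')$, the bubble has $L^2$ norm
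$\gtrsim\mu\rho^{1/2}$, while $h$ has $L^2$ norm
$\lesssim\mu^{1/2}\rho$. For small $c$ we obtain
$\mu^3\lesssim\tau\mu$. Hence $|q(t)|\lesssim\sqrt{T-t}$ without symmetry.
\end{remark}

\section{Proof of Theorem~\ref{thm:law}}\label{sec:law}

\subsection{The parabolic limit}

\begin{lemma}\label{lem:limit}
Let $u_n$ be admissible on $[T_n,T)$, where $T_n\to T$. Let
$t_n\in[T_n,T]$ and $\eps_n\to0$, with $\mu_n(T_n)\le C\eps_n$.
After passing to a subsequence, the intervals
$\eps_n^{-2}([T_n,T]-t_n)$ converge to a closed interval $I$, and
\[
 p_n(s)=\eps_n^{-1}q_n(t_n+\eps_n^2s)
\]
converges locally uniformly to a bounded continuous function $p$ on $I$.
Let $(s_1,s_0)$ be a component of $\{p\ne0\}$ in the interior of $I$.
If $s_0<\infty$, then $\re(\bar ap(s_0))=0$ and
\begin{equation}\label{eq:limit}
 p(s)=p(s_0)+\kappa a\sqrt{s_0-s}\qquad(s_1<s<s_0).
\end{equation}
If $a\ne0$, then the component is bounded and $s_1=\inf I$.
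\end{lemma}

\begin{proof}
We often omit the index $n$, and write $t=t_n+\eps^2s$.

\emph{Step 1: compactness.}
Lemma~\ref{lem:holder} gives
$|p_n(s)-p_n(s')|\lesssim\eps^{1/2}+|s-s'|^{1/4}$, and hence the
convergence of $p_n$. Let $w_n(s,r)$ be $r$ times the mean of $\psi(t)$
over $|x|=\eps r$, and define $v_n$ in the same way from $h(t)$. Then
$w_n-v_n\to p(s)$ for $r>0$, and $v_n(s,0)=0$. By Hardy's inequality and
\eqref{eq:apriori},
\[
 \int_0^{1/\eps}|\partial_rv_n|^2\,\mathrm dr
 \lesssim\eps^{-1}\delta^2\lesssim|p_n(s)|+o(1).
\]
As in \eqref{eq:tail-derivative}, $w_n$ is equicontinuous in $s$ as a
distribution on $r>0$. Therefore a subsequence of $v_n$ converges
locally uniformly to a continuous function $v$. The function $w=p+v$
satisfies
\begin{equation}\label{eq:w-bound}
 |w(s,r)-p(s)|\lesssim|p(s)|^{\frac12}r^{\frac12}.
\end{equation}

Suppose that $s_0<\infty$. Either $p(s_0)=0$, or $s_0$ is the right
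endpoint of $I$, where \eqref{eq:terminal} applies. In both cases,
\begin{equation}\label{eq:w-final}
 w(s_0,\cdot)\equiv p(s_0),\qquad\re(\bar ap(s_0))=0.
\end{equation}

\emph{Step 2: local decay.}
Fix a compact interval in $(s_1,s_0)$, and let $J$ be the corresponding
interval in the variable $t$. On $J$ we have
\[
 |q|\sim\eps,\quad\lambda\sim\eps^2,\quad\delta^2\lesssim\eps,\quad
 \alpha_\pm^2=o(\eps),\qquad\text{and }|J|\sim\eps^2.
\]
We claim that
\begin{equation}\label{eq:nu}
 \eps^{-2}\int_J\nu^2\,\mathrm dt=o(\eps).
\end{equation}
Fix $\sigma$ and take $K$ from Lemma~\ref{lem:decay}. Consider any
sequence of blocks $[\bar t,\bar t+K\bar\lambda^2]\subset J$, where bars
denote values at $\bar t$. On these blocks, set
\[
 H_n(s',y)=\eps^{-\frac12}\e^{-\ii\bar\theta}\bar\lambda^{\frac12}
 (\chi h)(\bar t+\bar\lambda^2s',\bar\lambda y).
\]
These functions are bounded in $L^\infty\dot H^1$. By
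\eqref{eq:modulation}, the rescaled bubble tends to $W$, and its time
derivative divided by $\eps^{1/2}$ is bounded. The rescaled $\cR$
divided by $\eps^{1/2}$ tends to zero in distributions.

Thus a subsequence of $H_n$ converges in $C_{s'}L^2_{\mathrm{loc}}$ to a
bounded multiple of a solution as in Lemma~\ref{lem:decay}. Since
$W^4\in L^{3/2}$, the integrals $\int W^4|H_n|^2$ converge as well.
It follows that, for large $n$, the mean of $\nu^2$ on every block is
$O(\sigma\eps)$. Cover $J$ by such blocks with bounded overlap and let
$\sigma\to0$. This proves \eqref{eq:nu}. By \eqref{eq:modulation}, we
also obtain
\begin{equation}\label{eq:qdot}
 \int_J|\dot q|\,\mathrm dt=o(\eps^{-\frac12}).
\end{equation}

\emph{Step 3: the boundary condition.}
Let $g\in C_c^\infty([0,\infty))$ be real and equal to one near zero. We
prove that, in distributions on $(s_1,s_0)$,
\begin{equation}\label{eq:neumann}
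 \ii\frac{\mathrm d}{\mathrm ds}\int_0^\infty wg\,\mathrm dr
 +\int_0^\infty wg''\,\mathrm dr+a=0.
\end{equation}
Fix $c\in\C$, and set $g_\eps(x)=g(|x|/\eps)$ and $\zeta=D_qW_q[c]$. Then
$\Delta\zeta+f'(W_q)\zeta=0$ and $|\zeta|\lesssim\eps^{-1}|W_q|$.
On the support of $g_\eps$ we have $B_q=W_q$ and
\begin{multline*}
 \Delta\psi+f(U+\psi)-f(U)\\
 =(\Delta+f'(W_q))(U+h)+O\bigl(1+|W_q|^3(1+|h|^2)+|h|^5\bigr).
\end{multline*}
Pairing the equation with $g_\eps\zeta$ therefore gives
\begin{equation}\label{eq:tested}
 \frac{\mathrm d}{\mathrm dt}\la\ii\psi,g_\eps\zeta\ra
 +\la U+h,[\Delta,g_\eps]\zeta\ra
 =\la\ii\psi,g_\eps\partial_t\zeta\ra+O\Big(\eps+\frac{\nu^2}{\eps}\Big).
\end{equation}
For $|x|\gg\eps^2$, the function $\zeta$ is asymptotic to $c/|x|$,
together with its gradient. Also $\int rg''=1$ and $\int g''=0$. Hence
\begin{align*}
 \eps^{-2}\la\ii\psi,g_\eps\zeta\ra&\to4\pi\re\Big(\ii\bar c\int wg\Big),\\
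 \la U+h,[\Delta,g_\eps]\zeta\ra&\to4\pi\re\Big(\bar c\Big(a+\int wg''\Big)\Big).
\end{align*}
By \eqref{eq:nu}, the last term in \eqref{eq:tested} has mean $o(1)$ on
$J$. Let $\phi=\phi(s)$ be a test function supported in the interval
fixed in Step~2. It remains to show that
\begin{equation}\label{eq:remaining}
 \int_J\phi\,\la\ii\psi,g_\eps\partial_t\zeta\ra\,\mathrm dt=o(\eps^2).
\end{equation}

From \eqref{eq:bubble},
\[
 |D_q^2W_q|+\eps|D_q^3W_q|\lesssim\eps^3(|x|+\eps^2)^{-3}.
\]
The right side has $L^{6/5}$ norm $O(\eps^2)$. Thus $h$ contributes
$O(\eps^{5/2}\int_J|\dot q|)=o(\eps^2)$ to \eqref{eq:remaining}.

The bubble contributes $\int_J\Omega(t)[\dot q]\,\mathrm dt$, where
$\Omega$ is the real linear form
\[
 \Omega(t)[z]=\phi\,\la\ii W_q,g_\eps D_q^2W_q[c,z]\ra.
\]
We have $|\Omega|\lesssim\eps^2$, and its derivative in $q$ is
$O(\eps)$. For $t,t'\in J$ with $|t-t'|\le\ell$ and
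$\eps^4\le\ell\le|J|$, Lemma~\ref{lem:holder} gives
\[
 |q(t)-q(t')|\lesssim\eps^{\frac12}\ell^{\frac14},\qquad
 |\Omega(t)-\Omega(t')|\lesssim\eps^{\frac32}\ell^{\frac14}.
\]
We estimate the integral by Young's argument with Riemann sums. Let
$S_\ell=\sum_i\Omega(t_i)[q(t_{i+1})-q(t_i)]$, taken over the dyadic
partition of $J$ with mesh $\ell$. Then
\[
 |S_{|J|}|\lesssim\eps^3,\qquad
 |S_\ell-S_{2\ell}|\lesssim\frac{\eps^2}{\ell}\,\eps^2\ell^{\frac12}
 =\eps^4\ell^{-\frac12}.
\]
Fix a large $L$ and take $\ell\sim L\eps^4$. Summing gives
$|S_\ell|\lesssim L^{-1/2}\eps^2+\eps^3$. By \eqref{eq:qdot},
\[
 \Big|\int_J\Omega[\dot q]\,\mathrm dt-S_\ell\Big|
 \lesssim L^{\frac14}\eps^{\frac52}\int_J|\dot q|\,\mathrm dt
 =L^{\frac14}o(\eps^2).
\]
Letting $n\to\infty$ and then $L\to\infty$ proves \eqref{eq:remaining}.
Since $c$ is arbitrary, \eqref{eq:neumann} follows.

\emph{Step 4: the explicit solution.}
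By linearity and approximation, \eqref{eq:neumann} says that the even
extension of $w$ satisfies
\[
 \ii\partial_sw+\partial_r^2w=-2a\,\delta_{r=0}\qquad\text{on }(s_1,s_0)\times\R.
\]
By \eqref{eq:w-bound} it is tempered, so Duhamel's formula applies. If
$s_0<\infty$, then \eqref{eq:w-final} gives
\[
 p(s)=p(s_0)-2\ii a\int_s^{s_0}\frac{\e^{\ii\pi/4}}{\sqrt{4\pi(s'-s)}}\,\mathrm ds'
 =p(s_0)+\kappa a\sqrt{s_0-s}.
\]

Finally, suppose that $a\ne0$. Apply \eqref{eq:neumann} with $g(r/R)$.
By \eqref{eq:w-bound}, the two integrals are $O(R^{3/2})$ and
$O(R^{-1/2})$, respectively. Fixing $R$ large bounds $s_0-s_1$.
By \eqref{eq:limit}, $\re(\bar ap(s_1))>0$. Thus $p(s_1)\ne0$, and so
$s_1=\inf I$.
\end{proof}

\subsection{The blow-up law}

\begin{proposition}\label{prop:law}
For every $\sigma>0$ there is $\tau_\sigma>0$ such that every admissible
solution satisfies
\begin{equation}\label{eq:law}
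 \bigl|q(t)-q_T-\kappa a\sqrt\tau\bigr|\le\sigma\bigl(|q_T|+\sqrt\tau\bigr)
 \qquad\text{whenever }\tau+|q_T|\le\tau_\sigma.
\end{equation}
\end{proposition}

\begin{proof}
Suppose first that $a\ne0$. We begin by showing that the bubble cannot
stay at a scale much smaller than $\tau$. We claim that, when
$\tau+\mu(t)$ is small enough,
\begin{equation}\label{eq:doubling}
 t<t'\le T,\quad|q(t')|\ge\tfrac12\mu(t)
 \quad\Longrightarrow\quad t'-t\le C\mu(t)^2.
\end{equation}
Otherwise, apply Lemma~\ref{lem:limit} to a sequence of counterexamples,
with $T_n=t$, $t_n=t'$, and $\eps_n=\mu(t)$. Then $|p(0)|\ge\frac12$ and
$\inf I=-\infty$, which contradicts the last assertion of that lemma.

Starting from $t^0=t$, let $t^{k+1}$ be the last time at which
$|q|\ge\frac12\mu(t^k)$. Either $t^{k+1}=T$, or
$\mu(t^{k+1})=\frac12\mu(t^k)$. Summing \eqref{eq:doubling} gives
\begin{equation}\label{eq:lower}
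 \sqrt\tau\lesssim\mu(t).
\end{equation}

Now let $a$ be arbitrary, and suppose that \eqref{eq:law} fails along a
sequence with $\tau+|q_T|\to0$. By \eqref{eq:apriori}, we may apply
Lemma~\ref{lem:limit} with $T_n=t$, $t_n=T$, and
$\eps_n=|q_T|+\sqrt\tau$. Then $I=[s_-,0]$ with $-1\le s_-\le0$.
To reach a contradiction, it suffices to prove that
$p(s)=p(0)+\kappa a\sqrt{-s}$ on $I$. We may assume that $s_-<0$.

If $a=0$, then $p$ is constant on each component of $\{p\ne0\}$, and
hence on $I$. If $a\ne0$, there is at most one component, and it starts
at $s_-$. By \eqref{eq:lower}, $\sup_{[s,0]}|p|\gtrsim\sqrt{-s}$, so this
component exists and ends at zero. Formula \eqref{eq:limit} finishes the
proof.
\end{proof}

Theorem~\ref{thm:law}(i) follows from Lemma~\ref{lem:apriori} and
Proposition~\ref{prop:law} with $q_T=0$.

\subsection{Existence}

\begin{proof}[Proof of Theorem~\ref{thm:law}\textup{(ii)}]
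We solve backward from small bubbles and select the stable mode by the
topological argument of C\^ote, Martel, and Merle~\cite{CMM}. Choose a
radial $Y\in C_c^\infty(\R^3)$ with $\la Y,A_-\ra=1$ that is orthogonal
to $A_+$, $Z_1$, and $Z_2$. For large $n$, set $q_T=\ii a/n$ and
$\lambda_T=|q_T|^2/3$. Let $u_{n,b}$ be the solution with
\[
 u_{n,b}(T)=u^*+B_{q_T}+b\lambda_T^2Y_{[q_T]},\qquad |b|\le|q_T|^{\frac34}.
\]
At time $T$ we have $\alpha_+=0$, $\alpha_-=b$, and
$\delta^2\lesssim|q_T|^{3/2}$. Since $\int_{\R^3}f(W_q)=4\pi q$,
\[
 \la f(\psi),U\ra=4\pi\re(\bar aq_T)+O(|q_T|^{\frac32})=O(|q_T|^{\frac32})
 \qquad\text{at }t=T.
\]
By \eqref{eq:expansion} and \eqref{eq:expansion-two}, condition
\eqref{eq:terminal} holds.

The numbers $\ii a$ and $\kappa a$ are linearly independent over $\R$.
Thus \eqref{eq:law} and \eqref{eq:apriori} give a small $\tau_1>0$,
independent of $n$ and $b$, such that
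\begin{equation}\label{eq:two-sided}
 |q|\sim|q_T|+\sqrt\tau,\qquad\delta^2\lesssim|q_T|+\sqrt\tau
\end{equation}
for $\tau\le\tau_1$, as long as the solution is admissible. These bounds
and (L1) continue the solution and its decomposition backward. Hence
admissibility can fail on $[T-\tau_1,T]$ only through $\Gamma$ exceeding two.

Let $\Sigma_\pm$ be the set of $b$ for which $\pm\alpha_->\mu^{3/4}$ at
some time in $(T-\tau_1,T]$, reached while $\Gamma<2$. These sets are
relatively open, by continuity of the flow. By \eqref{eq:cone}, once
$\Gamma\ge1$ it increases strictly backward in time. The sets are
therefore disjoint, and $\pm|q_T|^{3/4}\in\Sigma_\pm$. By connectedness,
some $b$ belongs to neither. We obtain a solution $u_n$ that satisfies
\eqref{eq:two-sided} on all of $[T-\tau_1,T]$.

By (L1), the $u_n$ are bounded in $X^1$ on compact subintervals of
$[T-\tau_1,T)$. They are then bounded in $L^4_tL^\infty_x$. Indeed, the
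Strichartz estimates of \cite{KV} and Bernstein's inequality give
\[
 \|P_Nu\|_{L^p_tL^\infty_x}\lesssim N^{\frac12-\frac2p}\|P_Nu\|_{X^1},
 \qquad p>\tfrac{10}3.
\]
Expand the fourth power and use the exponents
$\frac{14}3,4,4,\frac72$ in increasing order of frequency to sum.

Pass to a subsequence so that $u_n(T-\tau_1)$ converges weakly in $H^1$
and strongly in $L^2$. Let $u$ be the solution with the limit as its
datum at time $T-\tau_1$. Gronwall's inequality in $L^2$ shows that
$u_n(t)\rightharpoonup u(t)$ for $t<T$ in the lifespan of $u$. By
\eqref{eq:two-sided}, at every such time there is $q(t)$ with
\[
 |q(t)|\sim\sqrt\tau,\qquad\|u(t)-U(t)-B_{q(t)}\|_{H^1}^2\lesssim\sqrt\tau.
\]
By (L1), $u$ exists on $[T-\tau_1,T)$. It is even and satisfies
\eqref{eq:one-bubble}. It blows up at $T$ because it has no strong $H^1$
limit there. A time translation completes the proof.
\end{proof}

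\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Part (ii) is Theorem~\ref{thm:law}(ii) with a constant $u^*$ of mass
$m$. For the other parts, let $u$ be as in Theorem~\ref{thm:main}, and
assume that $E(u)\le e(m)$. Since $\partial_tu$ is bounded in $H^{-1}$,
$u(t)$ converges weakly in $H^1$ and strongly in $L^2$ to some $u^*$ of
mass $m$. We take $\eta\le\frac G6$.

\subsection{The energy of the background}

\begin{lemma}\label{lem:constant}
If $M(g)=m$ is small and $\|\nabla g\|_2^2\le\frac G2$, then
\[
 E(g)\ge e(m)-\frac G3+\frac14\|\nabla g\|_2^2.
\]
\end{lemma}

\begin{proof}
Write $g=g_0+g_1$, where $g_0$ is the mean, and let
$A=\|\nabla g\|_2^2$. Then $\|g_1\|_2^2\le\min(m,A)$. The Sobolev
inequality \cite[Lemma 2.1]{CW} gives, for small $m$,
\[
 \|g_1\|_6^6\le G^{-2}\bigl(A+c_0\min(m,A)\bigr)^3\le\frac A2.
\]
For the last bound, consider separately $A\ge\sqrt m$ and $A<\sqrt m$.
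In the expansion of $\|g_0+g_1\|_6^6$, the linear term vanishes. Young's
inequality gives
\[
 \|g\|_6^6\le\frac{m^3}{(2\pi)^6}+Cm^2A+\frac32\|g_1\|_6^6,
\]
and the lemma follows.
\end{proof}

\subsection{Profiles at the blow-up time}

Let $t_n\uparrow T$. By (L2), there are $t_n^-<t_n<t_n^+<T$, with
$t_n^\pm\to T$, such that
\begin{equation}\label{eq:large-z}
 \|u\|_{Z([t_n^-,t_n])}\to\infty,\qquad\|u\|_{Z([t_n,t_n^+])}\to\infty.
\end{equation}
We apply the profile decomposition of \cite[Proposition 5.4]{IP}, in the
form of \cite[Section 3.2]{CW}. Along a subsequence, $u(t_n)$ is the sum
of $u^*$, a remainder, and profiles
\[
 \bigl(\e^{-\ii s_n^j\Delta}T_{N_n^j}\varphi^j\bigr)(\cdot-x_n^j),\qquad
 T_N\varphi(x)=N^{\frac12}\chi(N^{\frac12}x)\varphi(Nx).
\]
Here $\varphi^j\in\dot H^1(\R^3)$, $N_n^j\to\infty$, and $s_n^j\to0$.
Either $s_n^j=0$, or $(N_n^j)^2|s_n^j|\to\infty$; in the latter case we
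call the profile \emph{dispersed}.

Put $a_j=\|\nabla\varphi^j\|_2^2$. Set $e_j=\frac12a_j$ for a dispersed
profile and $e_j=E(\varphi^j)$ otherwise. As in the proof of
\cite[Lemma 4.1]{CW},
\begin{equation}\label{eq:budget}
 \|\nabla u^*\|_2^2+\sum_ja_j+d\le G+\eta,\qquad
 E(u)=E(u^*)+\sum_je_j+\frac d2,
\end{equation}
where $d\ge0$ is the limiting kinetic energy of the remainder.

If $a_j\le G$ and $e_j<\frac G3$, Theorem~\ref{thm:euclidean} provides a
global Euclidean nonlinear profile with finite $L^{10}_{t,x}$ norm.
Suppose this held for every $j$. The proof of
\cite[Proposition 4.2]{CW} uses only these Euclidean solutions and an
$H^1$ bound, and it would bound $\|u\|_{Z([t_n^-,t_n^+])}$. This
contradicts \eqref{eq:large-z}. After relabeling, we therefore have
\begin{equation}\label{eq:bad}
 a_1>G\qquad\text{or}\qquad e_1\ge\frac G3.
\end{equation}

In either case $a_1\ge\frac{2G}3$. Hence $\|\nabla u^*\|_2^2$ and all the
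other $a_j$ are at most $\frac G2$, and $e_j\ge\frac13a_j$ for $j\ge2$.
Lemma~\ref{lem:constant} and \eqref{eq:budget} give
\begin{equation}\label{eq:budget-two}
 0\ge E(u)-e(m)\ge e_1-\frac G3
 +\frac14\Big(\|\nabla u^*\|_2^2+\sum_{j\ge2}a_j+d\Big).
\end{equation}
In particular, $e_1\le\frac G3$.

\begin{lemma}\label{lem:upper}
If $\eta$ and $m_0$ are small enough, then $a_1\le G$.
\end{lemma}

\begin{proof}
Suppose that $a_1>G$. Since $e_1\le\frac G3$, the first profile is not
dispersed. Let $V$ be the maximal Euclidean solution with
$V(0)=\varphi^1$, and let $I_V$ be its lifespan. Energy conservation and
the sharp Sobolev inequality give $\|\nabla V\|_2^2>G$ on $I_V$. We first
show that
\begin{equation}\label{eq:trapped}
 \|\nabla V(s)\|_2^2\le G+\eta\qquad(s\in I_V).
\end{equation}

Write $N=N_n^1$, and assume that $(T-t_n)N^2\to S\in[0,\infty]$. Along a
subsequence, the functions $N^{-1/2}u(t_n+N^{-2}s,x_n^1+N^{-1}y)$
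converge locally in $C_sL^5_y$ to a distributional solution
$\widetilde V$, defined for $s\le S$. It is weakly continuous in
$\dot H^1$, with $\widetilde V(0)=\varphi^1$ and
$\|\nabla\widetilde V\|_2^2\le G+\eta$.

Let $z=\widetilde V-V$, and suppose that $z(s_0)=0$. Weak continuity
gives $\|\nabla z(s)\|_2^2\le2\eta$ near $s_0$. We now use the uniqueness
argument of \cite[Section 16]{CKSTT}. Both nonlinearities lie in
$L^\infty L^{6/5}$, so the endpoint Strichartz estimate \cite{KT} gives
$z\in L^2L^6$ near $s_0$. Split $|V|^4$ into a bounded function and a
function that is small in $L^\infty L^{3/2}$. On a short interval, the
same estimate yields
\[
 \|z\|_{L^2L^6}\le\bigl(\tfrac12+C\eta^2\bigr)\|z\|_{L^2L^6}.
\]
Thus $\widetilde V=V$ wherever both are defined.

Suppose that $S\in I_V$, and take $s=S-\sigma$ with $\sigma>0$ small. For
large $n$, the function $u(t_n+N^{-2}s)$ differs from a translate of
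$T_NV(s)$ by $O(\sqrt{\eta+m})$ in $H^1$. The free evolution of
$T_NV(s)$ has $Z$ norm $o_{\sigma\to0}(1)$ on $[0,2\sigma N^{-2}]$,
uniformly for large $n$. By (L1), $u$ continues beyond $T$, which is
impossible. Hence $S\ge\sup I_V$, and \eqref{eq:trapped} follows.

Since $\|V\|_6^6=3\|\nabla V\|_2^2-6E(V)>G$, the stability of the Sobolev
inequality \cite{BE} places $V(s)$ within $o_{\eta\to0}(1)$ of $\cW$ for
all $s\in I_V$. Write $V=W_q(\cdot-x(s))+h$, with the five orthogonality
conditions, and define $\alpha=(\alpha_+,\alpha_-)$ as before. The bound
$E(V)\le\frac G3$ and \eqref{eq:coercive} give
$\|\nabla h\|_2\lesssim|\alpha|$. The Euclidean form of
\eqref{eq:modulation} is then
\[
 \frac{\mathrm d\alpha_\pm}{\mathrm ds'}=\pm e_0\alpha_\pm+O(|\alpha|^2),
 \qquad\mathrm ds'=\lambda^{-2}\,\mathrm ds.
\]
By the Euclidean local theory, $V$ extends from every time $s$ by
$c\lambda(s)^2$ in both directions, with comparable scale. Thus $s'$
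ranges over $\R$. Integrating from $\pm\infty$ gives
$\sup|\alpha|\lesssim\sup|\alpha|^2$. Hence $\alpha=0$ and $V(0)\in\cW$,
which contradicts $a_1>G$.
\end{proof}

\subsection{The minimal solutions}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:upper} and \eqref{eq:bad} give $e_1=\frac G3$. Equality
therefore holds throughout \eqref{eq:budget-two}. Thus $E(u)=e(m)$, which
proves (i). Moreover, $u^*$ is a constant $a$, there is only one profile,
and the remainder tends to zero. Omitting the translation, we have
\begin{equation}\label{eq:single}
 u(t_n)=a+\e^{-\ii s_n\Delta}T_{N_n}\varphi+o_{H^1}(1).
\end{equation}

No sequence $t_n\uparrow T$ can satisfy \eqref{eq:single} with a
dispersed profile. Indeed, by the extinction lemma
\cite[Lemma 4.3]{IP}, the free evolution of $u(t_n)$ would tend to zero
in $Z$ on one of the two intervals in \eqref{eq:large-z}. This is
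incompatible with (L1). Hence $s_n=0$.

Let $V$ be the Euclidean solution with datum $\varphi$. It is global by
Theorem~\ref{thm:euclidean}. For every fixed $s$, the Euclidean
approximation \cite[Lemma 4.2]{IP}, \cite[Lemma 3.2]{CW} and stability give
\[
 u(t_n+N_n^{-2}s)=a+T_{N_n}V(s)+o_{H^1}(1).
\]
This uses $V$ only on a compact interval, and the constant $a$ produces
an error $o(1)$ on intervals of length $O(N_n^{-2})$.

If $V$ scattered in either direction, we could let $s\to\pm\infty$ slowly
with $n$ and obtain \eqref{eq:single} with a dispersed profile. So $V$
does not scatter, and Theorem~\ref{thm:euclidean} gives
$\varphi\in\cW$. Since the sequence $t_n$ was arbitrary, there are
$q(t)\to0$ and $x(t)$ such that
\[
 u(t)-B_{q(t)}(\cdot-x(t))\to a\qquad\text{in }H^1.
\]
Remark~\ref{rem:translation} gives $|q(t)|\lesssim\sqrt{T-t}$.

If $u$ is even, comparing this decomposition with its reflection shows
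that $x(t)$ is within $o(\lambda(t))$ of a point of $\{0,\pi\}^3$. By
continuity of $u$ in $H^1$, this point is independent of $t$ near $T$.
Translating it to the origin preserves evenness, and
Theorem~\ref{thm:law}(i) gives $q(t)/\sqrt{T-t}\to\kappa a$. Finally,
$\frac13|\kappa a|^2=\frac{m}{6\pi^4}$.
\end{proof}

\begin{remark}
Evenness fixes the center of the bubble. Without it, the parabolic limit
is a point source with an unknown trajectory, and an exact law would
require a uniqueness theorem for that free boundary problem.
\end{remark}

\end{document}
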